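\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title[Pseudo-Anosov maps inside toral automorphisms]{A construction of pseudo-Anosov homeomorphisms inside a prescribed toral automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

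\begin{abstract}
We use twists to construct pseudo-Anosov homeomorphisms inside a prescribed hyperbolic toral automorphism. If the stable and unstable dimensions are both at least three, then some power of the automorphism preserves a topologically embedded closed orientable surface of genus at least two. The two dimensions need not be equal, and there is no further condition on the characteristic polynomial. In particular, Smale's question on invariant manifolds has a positive answer for a power of every such automorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed orientable surface of genus at least two. By the Nielsen--Thurston classification, a mapping class of $Y$ which is neither periodic nor reducible has a \emph{pseudo-Anosov} representative. This is a homeomorphism which stretches one of two transverse measured foliations by a factor $\lambda>1$ and contracts the other by the same factor \cite{Th}. Many examples are products of twists, as in the constructions of Thurston \cite{Th}, Penner \cite{Pe} and Verberne \cite{Ve}. A recurring problem is to decide which algebraic data such maps can carry \cite{HL,SS,Ve}.

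The linear counterpart of a pseudo-Anosov map is a \emph{hyperbolic} automorphism of $\TT^n=\RR^n/\ZZ^n$, given by a matrix $A\in\GL_n(\ZZ)$ with no eigenvalue on the unit circle. We write $E^u$ and $E^s$ for its unstable and stable subspaces. In this paper we prescribe $A$, and we ask for a pseudo-Anosov map which is a subsystem of a power of $A$.

\begin{definition}
A \emph{periodic surface} of $A$ is a subset $Y\subset\TT^n$, homeomorphic to a closed connected surface, such that $A^m(Y)=Y$ for some $m\geq1$.
\end{definition}

Smale asked whether a hyperbolic toral automorphism can have a compact invariant topological manifold of positive dimension which is not a finite union of subtori; see \cite{Hi,Ba}. Our main result shows that, after passing to a power, such manifolds are the rule.

\begin{theorem}\label{main}
Let $A$ be a hyperbolic automorphism of $\TT^n$ with $\dim E^u\geq3$ and $\dim E^s\geq3$. Then $A$ has an orientable periodic surface of genus at least two, on which a power of $A$ is conjugate to a pseudo-Anosov homeomorphism.
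\end{theorem}

\begin{example}
By Rouch\'e's theorem, $z^{p+q}-3z^q-1$ has $p$ roots outside the unit circle and $q$ roots inside it. Theorem \ref{main} applies to its companion matrix for all $p,q\geq3$. It also applies to $A\times A\times A$ for every hyperbolic automorphism $A$.
\end{example}

Some hypothesis on the dimensions is necessary.

\begin{proposition}\label{necessary}
If $A$ has a periodic surface of negative Euler characteristic, then $\dim E^u\geq2$ and $\dim E^s\geq2$.
\end{proposition}

We do not settle the case in which the smaller dimension is exactly two. Our proof puts graphs in general position, and this needs three dimensions.

Theorem \ref{main} has a topological half and an algebraic half. Fix $3\leq p\leq q$ and let $n=p+q$. For a $q\times p$ matrix $M$ and a $p\times q$ matrix $M'$, consider the shears of $\RR^p\times\RR^q$ given by
\[
H(M)=\begin{pmatrix}I&0\\M&I\end{pmatrix},\qquad V(M')=\begin{pmatrix}I&M'\\0&I\end{pmatrix}.
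\]

\begin{definition}
Let $S\colon\{1,\dots,p\}\to\{1,\dots,q\}$ be injective. A rational $q\times p$ matrix $M$ is \emph{$N$-dominant of type $S$} if $|M_{S(i),i}|\geq N$ for all $i$, and all other entries have absolute value at most $1$. We call these two kinds of entries \emph{big} and \emph{small}. An \emph{$N$-dominant product of length $r$} is a matrix
\[
T=V(M_r')H(M_r)\cdots V(M_1')H(M_1)
\]
in which $M_j$ and the transpose of $M_j'$ are $N$-dominant of the same type $S_j$, and the images of $S_1,\dots,S_r$ cover $\{1,\dots,q\}$.
\end{definition}

\begin{theorem}\label{twists}
For every $r$ there is an $N$ with the following property. Suppose that a hyperbolic matrix $B\in\GL_n(\ZZ)$ is conjugate over $\QQ$ to an $N$-dominant product of length $r$. Then there are a pseudo-Anosov homeomorphism $\phi$ of a closed orientable surface $Y$ and an embedding $\iota\colon Y\to\TT^n$ such that $\iota\circ\phi=B\circ\iota$.
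\end{theorem}

\begin{theorem}\label{factor}
There is an $r=r(p,q)$ with the following property. For every $N$ and every hyperbolic $A\in\GL_n(\ZZ)$ with $\dim E^u=p$ and $\dim E^s=q$, some positive power of $A$ is conjugate over $\QQ$ to an $N$-dominant product of length $r$.
\end{theorem}

We recall the earlier work on Smale's question. Hancock \cite{Hc} constructed invariant sets of intermediate dimension. Franks \cite{Fr2} and Ma\~n\'e \cite{Ma} showed that a compact invariant set containing a sufficiently regular arc contains a translate of a nontrivial subtorus. Fathi \cite{Fa} used the semiconjugacy of Franks \cite{Fr1} to map certain pseudo-Anosov systems onto invariant subsets of tori. His maps are locally injective away from the singularities. Barge and Kwapisz \cite{BK} proved that the semiconjugacy is injective almost everywhere when the foliations are orientable and the action on homology is hyperbolic. In the other direction, Band \cite{Ba} proved that injectivity fails for a class of examples, and Bouwman and Kwapisz \cite{BoK} proved that it fails in genus two for orientable foliations. These works start from a pseudo-Anosov map and look for a torus, whereas we start from the torus.

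We borrow several ideas. Our embedding is the semiconjugacy of Franks, and we pass to the pseudo-Anosov representative using Handel's shadowing theorem \cite{Ha}. Surfaces in products of graphs were studied by Cauty and Kuperberg; see \cite{KKS}. The cuts in the mod $2$ homology cover of a graph are used as in \cite{AGS}. Lemma \ref{pA} is modelled on the classical intersection inequality for multitwists \cite{Iv}.

\subsection*{Outline} Section \ref{Sec:Examples} gives two examples which motivate the construction. In Section \ref{Sec:Surface} we build a surface in a product of two graphs, and in Section \ref{Sec:Twists} we realize rational shears by twists on a cover of it. Section \ref{Sec:Embedding} contains the proofs of Theorem \ref{twists} and Proposition \ref{necessary}. In Section \ref{Sec:Algebraic} we prove Theorem \ref{factor} and deduce Theorem \ref{main}.

\section{Introductory Examples}\label{Sec:Examples}

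Edges of graphs have length one, and vectors are measured in the maximum norm. We write $\ee_k$ for the standard basis vectors. A product $\Gamma\times\Gamma'$ of graphs is a square complex. Suppose that a subcomplex $X$ is a closed surface, and that the squares of $X$ over an edge $e$ of $\Gamma$ form an annulus $e\times C_e$. We call this annulus a \emph{horizontal strip}. Twisting in horizontal strips preserves the first coordinate. \emph{Vertical} strips and twists are defined by exchanging the factors.

\begin{example}\label{torus}
If both graphs are circles, then $X$ is a torus, and the twists lift to $(x,y)\mapsto(x,y+Mx)$ and $(x,y)\mapsto(x+M'y,y)$. Apply them alternately to two points. The differences of the coordinates satisfy
\[
Y_j-Y_{j-1}=MX_j,\qquad X_{j+1}-X_j=M'Y_j .
\]
If $M,M'>2$, then taking suprema shows that every bounded solution vanishes. Thus each twist measures the coordinate which it preserves.
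\end{example}

\begin{example}
Let each graph consist of two circles with one edge in common, say $\Gamma=L_1\cup L_2$ and $\Gamma'=L_1'\cup L_2'$. The tori $L_1\times L_1'$ and $L_2\times L_2'$ meet in one square. Deleting the interior of this square leaves a surface of genus two. The cores of its three horizontal and three vertical strips form a closed chain of six curves. Twisting twice in each horizontal strip and then twice in each vertical strip, always to the right, gives a hyperelliptic lift of Verberne's map $\bar\phi$ on the six-times punctured sphere \cite[Section 2]{Ve}.
\end{example}

We will join many tori in this way. The pattern is chosen so that every entry of a shear is controlled by its own family of strips. A twist then draws one of the graphs in $\RR^p$ or $\RR^q$. We will perturb this drawing so that it separates points, and run a version of the argument in Example \ref{torus}.

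\section{Construction of the Surface}\label{Sec:Surface}

Throughout, $1\leq i\leq p$ and $1\leq k\leq q$. Let $K$ be the vector space over $\ZZ/2$ whose basis consists of $2pq$ symbols $s_{ik}$ and $s'_{ik}$. To each $\alpha\in K$ we attach sign vectors $a_\alpha\in\{\pm1\}^p$ and $b_\alpha\in\{\pm1\}^q$. All signs are positive for $\alpha=0$. Adding either $s_{ik}$ or $s'_{ik}$ to $\alpha$ changes the $i$-th sign of $a_\alpha$ and the $k$-th sign of $b_\alpha$.

For each $\alpha$, take an oriented circle $L_\alpha$ with $4pq$ edges, which are alternately called \emph{shared} and \emph{private}. Label the shared edges by the basis of $K$ in the following cyclic order. For $i=1,\dots,p$ in turn, place
\begin{itemize}
\item the labels $s_{i1},\dots,s_{iq}$, in this order if $a_\alpha(i)=1$ and in the reverse order otherwise;
\item then the labels $s'_{i1},\dots,s'_{iq}$, in some order.
\end{itemize}
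Since $q\geq3$, we may choose the latter orders so that cyclically consecutive labels always have different second indices.

For each label $s$, glue the edge labelled $s$ in $L_\alpha$ to the edge labelled $s$ in $L_{\alpha+s}$. Reverse the direction if $s=s_{ik}$, and preserve it if $s=s'_{ik}$. The result is a connected trivalent graph $\Gamma$, with one shared edge and two private edges at each vertex.

Let $\Omega$ be a wedge of $p$ oriented circles, with the $i$-th circle subdivided into edges $(i,1),\dots,(i,q)$. There is a map $\Gamma\to\Omega$ which sends each edge labelled $s_{ik}$ to $(i,k)$, collapses all other edges, and takes $L_\alpha$ once around the $i$-th circle in the direction $a_\alpha(i)$. The \emph{period} of an oriented cycle in $\Gamma$ is its class in $H_1(\Omega;\ZZ)=\ZZ^p$. Thus $L_\alpha$ has period $a_\alpha$.

Define $\Gamma'=\bigcup L'_\alpha$ in the same way, exchanging $(p,i,a,s_{ik})$ with $(q,k,b,s'_{ik})$. Periods in $\Gamma'$ lie in $\ZZ^q$, and $L'_\alpha$ has period $b_\alpha$.

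Two of the tori $L_\alpha\times L'_\alpha$ meet only when their indices differ by a basis element, and then they meet in one closed square. These squares are pairwise disjoint. Let $X\subset\Gamma\times\Gamma'$ be the union of the tori with the interiors of these squares deleted.

\begin{lemma}\label{surface}
The complex $X$ is a closed connected orientable surface with $\chi(X)<0$. For each edge $e$ of $\Gamma$, the squares of $X$ over $e$ form a strip $e\times C_e$, where $C_e$ is an embedded cycle in $\Gamma'$. Orient $C_e$ and let $v(e)\in\ZZ^q$ be its period.
\begin{enumerate}
\item If $e$ is labelled $s_{ik}$, then $v(e)=\pm2\ee_k$.
\item If $e\neq e'$ have a common vertex, then $v(e)$ and $v(e')$ are linearly independent.
\item If $e,f,e'$ is a path without backtracking and $f$ is private, then $v(e),v(f),v(e')$ are linearly independent.
\end{enumerate}
The symmetric statements hold for the edges of $\Gamma'$.
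\end{lemma}

\begin{proof}
Each gluing reverses direction in exactly one of the two graphs. The two tori containing a deleted square therefore induce opposite orientations on it. Hence $X$ is an orientable connected sum of tori, and each deleted square lowers the Euler characteristic by two.

If $e$ is a private edge of $L_\alpha$, then $C_e=L'_\alpha$ and $v(e)=\pm b_\alpha$. If $e$ is shared by $L_\alpha$ and $L_\beta$, then $C_e$ is $L'_\alpha\cup L'_\beta$ with the common open edge removed. Its period is $\pm(b_\alpha-b_\beta)$ for the label $s_{ik}$, and $\pm(b_\alpha+b_\beta)$ for the label $s'_{ik}$. The vectors $b_\alpha$ and $b_\beta$ differ only in the $k$-th sign. This proves (1) and (2).

In (3), let $f\subset L_\alpha$, and let $k\neq l$ be the second indices of the labels at its two ends. Then $v(e)\in\spn(b_\alpha,\ee_k)$ and $v(e')\in\spn(b_\alpha,\ee_l)$, and neither is a multiple of $b_\alpha$. The vectors $b_\alpha,\ee_k,\ee_l$ are independent because $q\geq3$. The symmetric statements use $p\geq3$ in the same way.
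\end{proof}

\section{Construction of the Twists}\label{Sec:Twists}

Every construction and statement in this section has a symmetric version, with the two graphs exchanged. We mark its objects with primes.

\subsection{Covers}
Let $\hat\Gamma\to\Gamma$ be the $\ZZ^p$-cover given by periods. Counting signed crossings of the edges labelled $s_{ik}$ gives a function $\xi_{ik}\colon\hat\Gamma\to\RR$. It is integer-valued on vertices, changes linearly by $\pm1$ along edges labelled $s_{ik}$, and is constant on all other edges. We normalize these functions so that
\[
\xi_{ik}(x+t)=\xi_{ik}(x)+t_i\quad(t\in\ZZ^p),\qquad |\xi_{ik}-\xi_{i1}|\leq1 .
\]
Put $\pi=(\xi_{11},\dots,\xi_{p1})\colon\hat\Gamma\to\RR^p$.

Sliding a point a signed distance $\sigma$ along a lift of $C_e$ changes $\pi'$ by $\sigma v(e)/|C_e|$, up to a bounded error. By Lemma \ref{surface}(2), there is therefore a constant $\sigma_0\geq1$ with this property: if $e\neq e'$ have a common vertex, and two slides along lifts of $C_e$ and $C_{e'}$ change $\pi'$ by vectors differing by at most $1$, then both slides have length at most $\sigma_0$. Choose $\sigma_0$ to serve for both graphs.

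Choose a finite connected cover $\Gamma_1\to\Gamma$ of girth greater than $2\sigma_0+2$, and let $\Gamma_2\to\Gamma_1$ be its mod $2$ homology cover. Let $G$ be the fibre product of $\Gamma_2$ and $\hat\Gamma$ over $\Gamma$. The group $\ZZ^p$ acts freely on $G$ with quotient $\Gamma_2$. We lift labels, periods and the functions $\xi_{ik}$ and $\pi$ to $G$. We write $d$ for the path metric, which is infinite between different components.

A component of the preimage of $C_e$ in $G'$ is a \emph{line} over $C_e$. Fix an integer $m_0\geq1$ such that translation by $m_0v(e)$ slides every such line along itself by $m_0|C_e|$ edges. We require this for every $e$, and for both graphs. Such an integer exists because $\Gamma_2$ and $\Gamma_2'$ are finite.

Let $\Sigma$ be a component of the preimage of $X$ in $G\times G'$, with a base vertex $(w_0,w_0')$. The periods $(a_\alpha,0)$ and $(0,b_\alpha)$ occur on loops in $X$ and span $\RR^n$. Hence the stabilizer of $\Sigma$ has finite index in $\ZZ^n$.

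\subsection{Displacements}
A \emph{displacement} is a continuous map $U\colon G\to\RR^q$, affine on edges, whose increment along each oriented edge $e$ has the form $n_ev(e)$. It is \emph{integral} if it sends vertices into $\ZZ^q$ and every $n_e$ lies in $m_0\ZZ$.

An integral displacement defines a \emph{horizontal twist} $h_U$ as follows. Suppose that $(x,y)$ lies in a strip over the edge $e$, and that $x$ is at distance $\tau$ from the initial vertex $w$ of $e$. Keep $x$ fixed, translate $y$ by $U(w)-U(w_0)$, and then slide it along its line by $\tau n_e|C_e|$ edges. At $\tau=1$ the slide is a translation by $n_ev(e)$, so these maps fit together. They form an orientation-preserving homeomorphism which fixes the base vertex, and so preserves $\Sigma$. If $h_U(x,y)=(x,y_1)$, then
\begin{equation}\label{move}
\pi'(y_1)-\pi'(y)=U(x)-U(w_0)+O(1),
\end{equation}
where the error is bounded in terms of $X$ alone.

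Call two edges \emph{neighbours} if they are equal, have a common vertex, or are joined by a single shared edge. The next lemma is the general position step.

\begin{lemma}\label{generic}
For every $R$ there are a displacement $\eta$ and a constant $c>0$ such that:
\begin{enumerate}
\item $|\eta|\leq1$, some positive multiple of $\eta$ is integral, and $\eta$ is invariant under a finite index subgroup of $\ZZ^p$;
\item the image of every edge has length at least $c$, and the image of any shared edge is longer, by at least $c$, than the images of any two private edges together;
\item if $x\in e$ and $x'\in e'$ satisfy $|\pi(x)-\pi(x')|\leq R$, and $e,e'$ are not neighbours, then $\eta(x)-\eta(x')$ is at distance at least $c$ from $\spn(v(e),v(e'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an edge $f$ of $\Gamma_1$, let $\chi_f\colon\Gamma_2\to[0,1]$ record the parity of the number of times a path from a base vertex crosses lifts of $f$. Extend it affinely over edges and lift it to $G$. Fix an integer $\ell>R+1$. Let $\mathcal U$ be the finite-dimensional space spanned by the displacements
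\[
\chi_f\,v(f)\qquad\text{and}\qquad\varphi(\xi_{ik})\,\ee_k ,
\]
where $\varphi$ is any $\ell$-periodic function which is affine between consecutive integers. The maps of the second kind are displacements by Lemma \ref{surface}(1).

Let $e,e'$ be as in (3), and put $W=\spn(v(e),v(e'))$. For $\eta\in\mathcal U$, the class of $\eta(x)-\eta(x')$ in $\RR^q/W$ does not depend on $x\in e$ and $x'\in e'$. We claim that it is nonzero for some $\eta\in\mathcal U$.

Suppose first that the images of $e$ and $e'$ in $\Gamma_2$ are not neighbours. Join an endpoint of one to an endpoint of the other by a path, and let $\gamma$ be the resulting mod $2$ chain in $\Gamma_1$. If some edge $f$ of $\gamma$ has $v(f)\notin W$, then $\chi_fv(f)$ proves the claim.

Otherwise consider the subgraph of $\Gamma_1$ formed by $\gamma$ and the images of $e$ and $e'$. All its periods lie in $W$. By Lemma \ref{surface}(3), every path of three edges without backtracking in this subgraph has a shared middle edge. Shared edges are never adjacent, so there is no such path of four edges. The subgraph is therefore a forest, and $\gamma$ is the path in it joining the images of the two endpoints. A mod $2$ chain determines the endpoint of a lift to $\Gamma_2$. Thus the tree lifts to a tree in $\Gamma_2$ containing the images of both $e$ and $e'$. These images are then neighbours, a contradiction.

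Suppose next that the images in $\Gamma_2$ are neighbours. Then $e'=e^*+t$, where $e^*$ is a neighbour of $e$ and $0<|t|\leq R+1$. Choose $i$ with $t_i\neq0$. The short path with first edge $e$ and last edge $e^*$ contains at most one shared edge. The space $W$ contains at most one coordinate axis, since it is either a line or a plane containing some $b_\alpha$. As $q\geq3$, we can choose $k$ such that $\ee_k\notin W$ and the path has no edge labelled $s_{ik}$. Now $\xi_{ik}$ is constant on $e$ and on $e'$, with values differing by $t_i$. A suitable $\varphi(\xi_{ik})\ee_k$ proves the claim.

Up to translation by $\ell\ZZ^p$ there are only finitely many pairs $e,e'$ in (3). Hence (3) holds, for some $c>0$, outside finitely many proper subspaces of $\mathcal U$. Condition (2) holds for some $c>0$ on a nonempty open set: take $\sum_f c_f\chi_fv(f)$, with $c_f=1$ for shared edges and with $c_f>0$ very small for private edges. Choose a rational point satisfying both conditions, and rescale it.
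\end{proof}

\subsection{Rational shears}
Put $\rho(s)=2m_0\lfloor s/2m_0\rfloor$. For a rational $q\times p$ matrix $M$, define $U_M$ on vertices by
\[
U_M=\sum_{i,k}\rho(M_{ki}\,\xi_{ik})\,\ee_k ,
\]
and extend it affinely. By Lemma \ref{surface}(1), this is an integral displacement. We will use
\[
U=U_M+\kappa\eta ,
\]
where $\eta$ comes from Lemma \ref{generic} and $\kappa\geq1$ makes $\kappa\eta$ integral. For all $t$ in a finite index subgroup of $\ZZ^n$ we have
\begin{equation}\label{equivariant}
h_U(z+t)=h_U(z)+H(M)t .
\end{equation}
In the same way, vertical twists realize the shears $V(M')$.

From now on, $C$ and the constants in $O(\cdot)$ depend only on $X$, the covers chosen above, and $r$. They do not depend on $\eta$, $\kappa$, $N$ or the matrices.

\begin{lemma}\label{expansion}
Let $\eta$ be given by Lemma \ref{generic} for the number $R$. There is $c_1>0$, depending on $\eta$, with the following property. Let $M$ be $N$-dominant with $N\geq4\kappa+2m_0$. Suppose that $|\pi(x)-\pi(x')|\leq R$, and that $|\xi_{ik}(x)-\xi_{ik}(x')|<1$ whenever $M_{ki}$ is big. Then
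\[
|U(x)-U(x')|\geq c_1\kappa\min\{1,d(x,x')\}-C(1+R).
\]
Moreover, $|n_e|\geq c_1\kappa-C$ for every edge $e$.
\end{lemma}

\begin{proof}
Split $U_M=U_{\rm big}+U_{\rm small}$ according to the entries of $M$. Then $U_{\rm small}(x)-U_{\rm small}(x')=O(1+R)$, and $U_{\rm small}$ has increments $O(1)$ on edges. It remains to estimate $U_*=U_{\rm big}+\kappa\eta$. Let $x\in e$ and $x'\in e'$.

Consider a big entry $M_{ki}$. If neither $e$ nor $e'$ is labelled $s_{ik}$, then $\xi_{ik}(x)$ and $\xi_{ik}(x')$ are integers, so they are equal. Otherwise $\ee_k$ is parallel to $v(e)$ or $v(e')$. It follows that
\[
U_{\rm big}(x)-U_{\rm big}(x')\in\spn(v(e),v(e')).
\]
If $e,e'$ are not neighbours, Lemma \ref{generic}(3) now gives $|U_*(x)-U_*(x')|\geq c\kappa$.

The increments of $U_*$ and $\kappa\eta$ agree, except on the shared edges belonging to big entries. On those edges the increment of $U_*$ has length at least $N-2m_0-2\kappa\geq2\kappa$, so it is at least as long as that of $\kappa\eta$. Thus $U_*/\kappa$ satisfies Lemma \ref{generic}(2). This gives the bound on $n_e$. It also gives the required inequality when $e=e'$, and when $e,e'$ are private edges joined by a shared edge. When $e\neq e'$ have a common vertex, we combine it with Lemma \ref{surface}(2).
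\end{proof}

\section{Embedding the Surface}\label{Sec:Embedding}

Let $T$ be an $N$-dominant product of length $r$. Realize its factors by the twists with displacements
\[
U_j=U_{M_j}+\kappa\eta,\qquad U_j'=U'_{M_j'}+\kappa'\eta' .
\]
Let $f\colon\Sigma\to\Sigma$ be their composition, and extend the sequence of twists periodically to all $j\in\ZZ$. Put $P=(\pi,\pi')\colon\Sigma\to\RR^n$. Call two points of $\Sigma$ \emph{close} if their first coordinates, and also their second coordinates, are at distance less than $1/2$.

\begin{lemma}\label{close}
We can choose $\eta,\kappa,\eta',\kappa'$ and $N$, depending only on $r$, so that the following holds. If $P(f^jz)-P(f^jz')$ is bounded for $j\in\ZZ$, then the images of $z$ and $z'$ are close after every twist, in both directions of time. The twisting numbers $|n_e|$ may also be made larger than any prescribed constant.
\end{lemma}

\begin{proof}
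Let $x_j,x_j'$ be the first coordinates of the two points during the $j$-th horizontal twist. Let $y_j,y_j'$ be their second coordinates during the vertical twist which follows it. Put
\[
X_j=\pi(x_j)-\pi(x_j'),\qquad Y_j=\pi'(y_j)-\pi'(y_j').
\]
Both $\mathcal X=\sup|X_j|$ and $\mathcal Y=\sup|Y_j|$ are finite. By \eqref{move},
\begin{align}
U_j(x_j)-U_j(x_j')&=Y_j-Y_{j-1}+O(1),\label{hor}\\
U_j'(y_j)-U_j'(y_j')&=X_{j+1}-X_j+O(1).\label{ver}
\end{align}

If $k=S_j(i)$, the $k$-th coordinate of the left side of \eqref{hor} is
\[
(M_j)_{ki}\bigl(\xi_{ik}(x_j)-\xi_{ik}(x_j')\bigr)+O(\kappa+\mathcal X),
\]
and the $i$-th coordinate of the left side of \eqref{ver} is
\[
(M_j')_{ik}\bigl(\xi'_{ki}(y_j)-\xi'_{ki}(y_j')\bigr)+O(\kappa'+\mathcal Y).
\]
Let $\theta$ be the supremum of the absolute values of all the differences of $\xi$ and $\xi'$ displayed here. Then
\begin{equation}\label{theta}
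\theta\leq C(\kappa+\kappa'+\mathcal X+\mathcal Y)/N .
\end{equation}
We have $\mathcal X\leq2+\theta$, and $|Y_j(k)|\leq2+\theta$ whenever $k$ is in the image of $S_j$. For any other $k$, equation \eqref{hor} gives $Y_j(k)-Y_{j-1}(k)=O(\kappa+\mathcal X)$. Every $k$ is in the image of one of any $r$ consecutive maps $S_j$. Therefore $\mathcal Y\leq C(\kappa+\theta)$.

Substitute these bounds in \eqref{theta}. If $N$ is a sufficiently large multiple of $\kappa+\kappa'$, we obtain
\begin{equation}\label{apriori}
\theta<1,\qquad\mathcal X\leq3,\qquad\mathcal Y\leq C_1\kappa ,
\end{equation}
where $C_1$ is independent of $\eta,\kappa,\eta',\kappa'$.

Now make the choices in the following order. Take $\eta$ from Lemma \ref{generic} with $R=3$, and take $\kappa$ large. Take $\eta'$ with $R=C_1\kappa$, and take $\kappa'$ large. Finally take $N$ large.

By \eqref{apriori}, the right side of \eqref{ver} is $O(1)$. Lemma \ref{expansion} gives
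\[
c_1'\kappa'\min\{1,d(y_j,y_j')\}\leq C(1+C_1\kappa),
\]
so $d(y_j,y_j')<1/2$ by the choice of $\kappa'$. In particular $|Y_j|\leq1$, and the right side of \eqref{hor} is now also $O(1)$. Lemma \ref{expansion} gives $c_1\kappa\min\{1,d(x_j,x_j')\}\leq C$. Hence $d(x_j,x_j')<1/2$ by the choice of $\kappa$. The last assertion follows from the final statement of Lemma \ref{expansion}.
\end{proof}

Two close points lie in the open star of a vertex of $\Sigma$, which is a disc. A path joining them in this disc will be called \emph{short}. Its homotopy class does not depend on the vertex, since two such stars meet in the open star of a cell.

\begin{lemma}\label{short}
Let $h$ be a horizontal or vertical twist. If $z,z'$ are close and $h(z),h(z')$ are close, then $h$ takes the homotopy class of a short path to that of a short path.
\end{lemma}

\begin{proof}
By symmetry we assume that $h$ is horizontal. Let $(w,w')$ be a vertex whose open star contains $z$ and $z'$. Choose strips $e\times L$ and $e'\times L'$ through this vertex, containing $z$ and $z'$ respectively.

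If $e=e'$, then $L=L'$, since distinct lines over $C_e$ are disjoint. The twist takes this strip to a strip. Strips are simply connected, and close points in a strip are joined by a short path within it. The conclusion follows.

Suppose that $e\neq e'$. The twist translates both second coordinates by the same vector, and then slides them along lines over $C_e$ and $C_{e'}$. The points are close before and after the twist, so both slides have length at most $\sigma_0$.

Let $\Sigma_w$ be the part of $\Sigma$ over the open star of $w$. It deformation retracts onto a subgraph of $\{w\}\times G'$. On $\Sigma_w$, the twist is homotopic to a translation, by undoing the slides. Consider the loop in $\Sigma_w$ formed by the image of a short path and a short path between the images. Its projection to $G'$ is homotopic to a loop made of the two slides and two segments shorter than $1/2$. This loop is shorter than the girth of $G'$, so it is null-homotopic in that subgraph.
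\end{proof}

Now suppose that $T=gBg^{-1}$, where $g\in\GL_n(\QQ)$ and $B$ is as in Theorem \ref{twists}. Put $\Lambda=Dg(\ZZ^n)$, where $D$ is a sufficiently divisible integer. We may arrange that $\Lambda$, and its images under the partial products of the shears, stabilize $\Sigma$ and lie in the subgroups where \eqref{equivariant} and its vertical version hold. Then
\[
T\Lambda=\Lambda,\qquad f(z+t)=f(z)+Tt\quad(t\in\Lambda).
\]
So $f$ descends to the closed orientable surface $Y=\Sigma/\Lambda$. This surface covers $X$, and hence has genus at least two. The map $T$ on $\RR^n/\Lambda$ is isomorphic to $B$ on $\TT^n$.

\begin{lemma}\label{pA}
If all twisting numbers are sufficiently large in terms of $X$, then the mapping class of $f$ on $Y$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
Vertex links in $\Sigma$ are cycles of length at least four, so its universal cover $\tilde\Sigma$ is a CAT(0) square complex. Its hyperplanes are the \emph{midlines} of the strips. A shortest edge path crosses exactly the midlines separating its endpoints, once each, and two midlines cross at most once \cite{Sa}.

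For vertices $z,z'$, let $I(z,z')$ and $I'(z,z')$ count the separating midlines of horizontal and of vertical strips. Let $h$ be a lift of a horizontal twist. It preserves $I$, and we claim that
\begin{equation}\label{growth}
I'(z,z')+I'(hz,hz')\geq3I(z,z').
\end{equation}

Take a shortest edge path from $z$ to $z'$, and write $I=I(z,z')$ and $I'=I'(z,z')$. The image of the path is homotopic to an edge path which crosses $I$ horizontal strips in succession. This new path consists of $I$ crossing edges, $I'$ translated edges, and one additional segment of length $|n_e||C_e|$ along the boundary of each strip.

Two consecutive strips have boundary lines in the same tree, lying over a vertex of $\Gamma$. A vertical midline meeting both strips crosses an edge common to these lines. If the lines lie over the same cycle $C_e$, they are disjoint. Otherwise their intersection is a path lying over a proper subarc of $C_e$. So the number of vertical midlines meeting both strips is at most the number $c_0$ of edges of $\Gamma'$.

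A vertical midline which meets two of the strips meets all those between them. Thus at least $(\min|n_e|-2c_0)I$ vertical midlines cross exactly one of the additional segments. All but at most $I'$ of them are crossed just once by the new path, and hence separate $hz$ from $hz'$. This proves \eqref{growth} when $\min|n_e|\geq2c_0+3$. The symmetric inequality holds for vertical twists.

Suppose that a power of $f$ fixes the conjugacy class of a nontrivial $\gamma\in\pi_1(Y)$. Apply these inequalities to $z$ and $\gamma^\ell z$, divide by $\ell$, and let $\ell\to\infty$. Number all the twists consecutively, and let $I_j$ be the limiting count of the midlines in which the $j$-th twist takes place, at the time of that twist. These limits are independent of $z$ and invariant under conjugation. Thus $(I_j)$ is a periodic nonnegative sequence satisfying $I_{j-1}+I_{j+1}\geq3I_j$. It must vanish. But $I_0+I_1$ is the stable word length of $\gamma$ in the $1$-skeleton, which is positive. Hence $f$ is neither periodic nor reducible.
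\end{proof}

We use the following theorem of Handel \cite[Theorem 1]{Ha}. Let $\phi$ be a pseudo-Anosov homeomorphism of a closed orientable surface, and let $f$ be a homeomorphism homotopic to it. Choose lifts to the universal cover which are related by lifting the homotopy. Then every $\tilde\phi$-orbit stays within bounded distance of some $\tilde f$-orbit for all integer times. Moreover, no two distinct points have $\tilde\phi$-orbits which stay within bounded distance for all integer times.

\begin{proof}[Proof of Theorem \ref{twists}]
Make the choices in Lemma \ref{close}, with twisting numbers large enough for Lemma \ref{pA}. Let $\phi$ be the pseudo-Anosov representative of $f$ on $Y$. Choose corresponding lifts to $\tilde\Sigma$, and lift $P$ as well.

The function $\psi=P\circ\tilde\phi-T\circ P$ is invariant under $\pi_1(Y)$, so it is bounded. Split it as $\psi^u+\psi^s$ along the unstable and stable subspaces of $T$. Following Franks, set
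\[
\tilde\iota=P+\sum_{j\geq0}T^{-j-1}\psi^u\circ\tilde\phi^{\,j}-\sum_{j\geq1}T^{j-1}\psi^s\circ\tilde\phi^{-j}.
\]
The series converge uniformly, $\tilde\iota-P$ is bounded, and $\tilde\iota\circ\tilde\phi=T\circ\tilde\iota$. The map $\tilde\iota$ descends to a continuous map $\iota\colon Y\to\RR^n/\Lambda$ with $\iota\circ\phi=T\circ\iota$. Since $Y$ is compact, it remains to prove that $\iota$ is injective.

Suppose that $\iota(a)=\iota(a')$. As $\Sigma$ is connected, $\pi_1(Y)\to\Lambda$ is onto. We can therefore choose lifts with $\tilde\iota(\tilde a)=\tilde\iota(\tilde a')$. The difference of the values of $P$ along their $\tilde\phi$-orbits is bounded. Let $\tilde z$ and $\tilde z'$ have $\tilde f$-orbits shadowing these orbits. Their projections $z,z'\in\Sigma$ satisfy the hypothesis of Lemma \ref{close}, so they are close after every twist.

Replace $\tilde a'$ and $\tilde z'$ by their images under one element of $\pi_1(\Sigma)$, so that $\tilde z$ and $\tilde z'$ are joined by the lift of a short path. By Lemma \ref{short}, the same is true of $\tilde f^j\tilde z$ and $\tilde f^j\tilde z'$ for every $j\in\ZZ$. Hence the $\tilde\phi$-orbits of $\tilde a$ and $\tilde a'$ stay within bounded distance. Handel's theorem gives $\tilde a=\tilde a'$, so $a=a'$.
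\end{proof}

\begin{proof}[Proof of Proposition \ref{necessary}]
Let $A^m$ preserve the surface $Y$. Its restriction to $Y$ is expansive. By the theorem of Hiraide and Lewowicz \cite{Hd,Le}, an expansive homeomorphism of a closed surface of negative Euler characteristic is conjugate to a pseudo-Anosov map. Its foliations have a singular point with at least three prongs. The local unstable set of this point in $Y$ therefore contains a tripod. This set lies in a local unstable manifold of $A^m$, which is a disc of dimension $\dim E^u$. A tripod does not embed in an interval, so $\dim E^u\geq2$. Apply the same argument to $A^{-1}$.
\end{proof}

\section{Number-Theoretic Properties}\label{Sec:Algebraic}

We now show that dominant products impose no further restriction on the eigenvalues. The basic identity is
\begin{equation}\label{block}
H\bigl(-M(I+M'M)^{-1}\bigr)\,V(M')\,H(M)=
\begin{pmatrix}I+M'M&M'\\0&(I+MM')^{-1}\end{pmatrix}.
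\end{equation}
We call this matrix the \emph{block} of $(M,M')$, and we call $-M(I+M'M)^{-1}$ its \emph{correction}. Blocks belong to the group $\mathcal P$ of real block upper triangular matrices of determinant one.

Fix $N\geq1$ and put $N_1=N+4$. Let $J_S$ be the $q\times p$ matrix with $J_S\ee_i=\ee_{S(i)}$. A block is \emph{standard of type $S$} if
\[
M=N_1J_S,\qquad M'=DJ_S^{T},
\]
where $D$ is rational and diagonal, with entries at least $N_1$. Its upper left part is then $I+N_1D$. Its lower right part is diagonal, with entry $(1+N_1D_{ii})^{-1}$ in position $S(i)$ and entry $1$ outside the image of $S$. The entries of its correction have absolute value less than $1/4$.

A block is \emph{nearly standard} if $M$ and $M'$ are rational and within $1/4$ of standard ones in each entry, and the entries of its correction have absolute value at most $1/2$.

\begin{lemma}\label{open}
There are a product $F_0$ of standard blocks and a neighbourhood $\mathcal O$ of $F_0$ in $\mathcal P$ such that every rational $F\in\mathcal O$ is a product of nearly standard blocks of the same types. The list of types depends only on $p$ and $q$, and their images cover $\{1,\dots,q\}$.
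\end{lemma}

\begin{proof}
We take $F_0=F_3F_2F_1$, and use the three factors to adjust the upper left, lower right and upper right parts in turn. All perturbations below are rational. They can be made arbitrarily small by taking $F$ close to $F_0$.

Let $F_3$ be one standard block. Replacing its $D$ by an arbitrary nearby $p\times p$ matrix makes $I+N_1D$ any nearby matrix. The later adjustments will not change any upper left part. So we use $F_3$ to give the product the same upper left part as $F$. The remaining discrepancy in the lower right part is a rational matrix near the identity, of determinant one.

There is a fixed list of off-diagonal positions such that every rational matrix near the identity in $\SL_q$ is a product of elementary matrices, in these positions, with small rational entries. Indeed, Gaussian elimination reduces this to the matrices $\diag(t,t^{-1})$ with $t$ near $1$. Write $t=1+ab$ with $a,b$ small and rational. The scalar case of \eqref{block} then expresses $\diag(t,t^{-1})$ as a product of four small elementary matrices.

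For each position $(k,l)$ in this list, include in $F_2$ a standard block with $D=N_1\diag(1,\dots,p)$ and with $k$ in the image of its type. Its lower right part $Q=\diag(c_1,\dots,c_q)$ has $c_k\neq c_l$. Let $g=I+sE_{kl}$, where $E_{kl}$ is a matrix unit, and replace $(M,M')$ by $(gM,M'g^{-1})$. This preserves the upper left part and replaces $Q$ by
\[
gQg^{-1}=\bigl(I+s(1-c_k/c_l)E_{kl}\bigr)Q .
\]
Moving an elementary matrix past a diagonal matrix only rescales its off-diagonal entry. Therefore $F_2$ can correct the discrepancy in the lower right part.

Let $F_1$ be a product of standard blocks with $D=N_1I$, whose types $S_j$ have images covering $\{1,\dots,q\}$. In the $j$-th of them replace $(M,M')$ by $(Mh_j^{-1},h_jM')$, with $h_j\in\GL_p(\QQ)$ near the identity. Both diagonal parts are unchanged. The upper right part of the whole product changes by
\[
\sum_j N_1B_j(h_j-I)J_{S_j}^{T}Q_j .
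\]
Here the $Q_j$ are fixed invertible diagonal matrices, and the $B_j$ lie near fixed invertible matrices. The $j$-th term can be any small rational matrix supported on the columns in the image of $S_j$. So we can correct the upper right part as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
For every pair $(i,k)$, choose a standard block whose type satisfies $S(i)=k$. Take all its diagonal entries of $D$ equal to $N_1$, except for the $i$-th, which is allowed to be larger. Increasing this entry multiplies the $i$-th entry of the upper left part by a factor $\tau_{ik}\geq1$. It divides the $k$-th entry of the lower right part by the same factor. Every rational $\tau_{ik}\geq1$ occurs.

Let $Z(\tau)$ be the product of these $pq$ blocks. The diagonal parts of $Z(\tau)F_0$ are
\begin{equation}\label{diagonal}
\diag\Bigl(\beta_i\prod_k\tau_{ik}\Bigr)_i\qquad\text{and}\qquad\diag\Bigl(\gamma_k\prod_i\tau_{ik}^{-1}\Bigr)_k ,
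\end{equation}
where $\beta_i,\gamma_k>0$ are fixed and $\prod\beta_i\prod\gamma_k=1$.

Let $\mu_1,\dots,\mu_p>1$ and $\nu_1,\dots,\nu_q<1$ be the moduli of the eigenvalues of $A$. For large $m$, the numbers
\[
u_i=m\log\mu_i-\log\beta_i,\qquad w_k=-m\log\nu_k+\log\gamma_k
\]
are positive. They have the same sum $\sigma$, because $|\det A|=1$. Setting $\log\tau_{ik}=u_iw_k/\sigma$ makes the two matrices in \eqref{diagonal} equal to $\diag(\mu_i^m)$ and $\diag(\nu_k^m)$. We replace the $\tau_{ik}$ by rational numbers with arbitrarily small relative error.

There are arbitrarily large $m$ for which the arguments of all eigenvalues of $A^m$ are as close to zero as we like. For such $m$ we have $\det A^m=1$. Use a real Jordan form in which the nilpotent parts are very small. Then $A^m$ is conjugate over $\RR$ to the block diagonal matrix with parts
\[
\diag(\mu_i^m)K_1\qquad\text{and}\qquad\diag(\nu_k^m)K_2 ,
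\]
where $K_1$ and $K_2$ are as close to the identity as we like.

Consequently we can choose $m$, a rational $\tau$, and $F\in\mathcal O$ so that $Z(\tau)F$ has exactly these diagonal parts. The two parts have disjoint spectra. Hence $Z(\tau)F$ is conjugate to $A^m$ over $\RR$.

Fix $m$ and $\tau$, and take $\mathcal O$ to be open. Consider the matrices
\[
H(E)\,Z(\tau)\,F,\qquad F\in\mathcal O,\quad |E_{ki}|<1/4 .
\]
They form an open subset of $\SL_n(\RR)$. Indeed, a matrix in $\SL_n(\RR)$ with invertible upper left part factors uniquely as $H(E)$ times an element of $\mathcal P$, and the factors are rational functions of the matrix. This open set contains a real conjugate of $A^m$. Since $\GL_n(\QQ)$ is dense in $\GL_n(\RR)$, it also contains a rational conjugate. For that conjugate, both $E$ and $F$ are rational.

By Lemma \ref{open}, this conjugate is $H(E)$ times a product of $r$ nearly standard blocks. Here $r$ depends only on $p$ and $q$, and the images of the types cover $\{1,\dots,q\}$. Expand each block using \eqref{block}, and merge its correction with the horizontal shear of the block applied next. After a cyclic conjugation, $H(E)$ and the last correction merge with the first horizontal shear.

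Each resulting matrix differs from a standard one by at most $1/4+1/2+1/4=1$ in every entry. Since $N_1=N+4$, the product is $N$-dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $A$ by $A^{-1}$ if necessary, we may assume that $p=\dim E^u\leq\dim E^s=q$. Take $r$ from Theorem \ref{factor}, and then take $N$ from Theorem \ref{twists}. By Theorem \ref{factor}, some power $A^m$ is conjugate over $\QQ$ to an $N$-dominant product of length $r$. Apply Theorem \ref{twists} with $B=A^m$.
\end{proof}

\begin{remark}
The embedding $\iota$ is surjective on fundamental groups. Its preimages under multiplication by positive integers on $\TT^n$ are therefore connected surfaces, all invariant under the same power $A^m$. They have unbounded genus, and every nonempty open subset of $\TT^n$ meets one of them.
\end{remark}

\begin{remark}
An invariant surface with nonzero class in $H_2(\TT^n;\RR)$ forces two eigenvalues of $A^m$ to have product $\pm1$. Our surfaces avoid this restriction. The class of $X$ in $\bigwedge^2\RR^n$ is $\sum_\alpha(a_\alpha,0)\wedge(0,b_\alpha)$. This vanishes because each function $\alpha\mapsto a_\alpha(i)b_\alpha(k)$ is a nontrivial character of $K$.
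\end{remark}

\end{document}
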